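\documentclass[reqno, oneside]{amsart}
\usepackage{amssymb,dsfont,hyperref}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{exm}[thm]{Example}

\DeclareFontFamily{U}{rcjhbltx}{}
\DeclareFontShape{U}{rcjhbltx}{m}{n}{<->rcjhbltx}{}
\DeclareSymbolFont{hebrewletters}{U}{rcjhbltx}{m}{n}
\DeclareMathSymbol{\tsadi}{\mathord}{hebrewletters}{118}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\CMon}{\mathrm{CMon}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Span}{\mathrm{Span}}
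\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\one}{\mathds{1}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hK}{\widehat{K}}

\begin{document}

\begin{abstract}
Let $\tsadi_n$ be the universal stable higher semiadditive $\infty$-category of height $n$. For every $n\geq 2$ we construct an $\F_p$-oriented commutative algebra in $\tsadi_n$ whose underlying spectrum has the $p$-complete sphere as a retract. Thus $\tsadi_n\to\Sp_{T(n)}$ is not an equivalence at any positive height, which extends a theorem of Yuan at height $1$, and Schlank's conjectural characterization of $\Sp_{T(n)}$ by orientability fails for all $n\geq 2$. We also show that the unit of $\tsadi_1$ is $\bS[t^{\pm1}]^\wedge_p$. The main tool is a Segal conjecture for $p$-finite spaces, which further shows that a stable $1$-semiadditive $\infty$-category need not be $\infty$-semiadditive.
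\end{abstract}

\title{Connective spectra of every semiadditive height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a finite group. A finite $G$-set is a family of finite sets indexed by $BG$, and its set of orbits can be regarded as the sum of this family. The groupoid of finite sets therefore has more structure than a commutative monoid: one can add up families indexed by $\pi$-finite spaces. Objects with such sums are called \emph{higher commutative monoids} \cite{Har}.

By theorems of Hopkins--Lurie \cite{HL} and Carmeli--Schlank--Yanovski \cite{CSY1}, the $\infty$-categories $\Sp_{K(n)}$ and $\Sp_{T(n)}$ are \emph{$\infty$-semiadditive}, so that each of their objects is canonically a higher commutative monoid.\footnote{Throughout, $p$ is an arbitrary fixed prime.} The integer $n$ can be read off from this structure as the \emph{semiadditive height}. There is a universal presentable, stable, $p$-local, $\infty$-semiadditive $\infty$-category $\tsadi_n$ of height $n$ \cite[Theorem F]{CSY2}, with an underlying spectrum functor $U\colon\tsadi_n\to\Sp$. An early version of \cite{CSY2} conjectured that $\tsadi_n\to\Sp_{T(n)}$ is an equivalence. This holds for $n=0$. For $n=1$, Yuan disproved it by group completing the example of finite sets.

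\begin{thm}[{Yuan \cite[Theorem 1.4]{Y}}]
The $p$-complete sphere $\bS_p$ underlies a commutative algebra $\bS_p^{\tsadi_1}\in\CAlg(\tsadi_1)$.
\end{thm}

Subramanian has since lifted a large class of bounded below spectra to $\tsadi_1$ \cite[\S4]{Sub}. To our knowledge, no counterexample has been given at a higher height.

Yuan's algebra also lacks a basic property of $T(n)$-local rings: no faithful extension of it is \emph{$\F_p$-oriented}, that is, has an invertible Fourier transform in the sense of \cite{BCSY} (see \S\ref{sub:or}). The universal way to impose this property is a localization $\widehat\tsadi_n$ of $\tsadi_n$ \cite[\S2]{My}, and the conjecture was repaired as follows.

\begin{cnj}[{Schlank; see \cite[Conjecture 1.2]{My}}]\label{cnj}
The functor $\widehat\tsadi_n\to\Sp_{T(n)}$ is an equivalence.
\end{cnj}

Myers \cite{My} gives evidence for this at height $1$, and reports unpublished work of Burklund on that case. Our main result is a counterexample to both conjectures at every height $n\geq2$. We write $\bS_p[Y]=(\Sigma^\infty_+Y)^\wedge_p$.

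\begin{thm}\label{thm:main}
For every $n\geq2$ there is an $\F_p$-oriented algebra $R\in\CAlg(\tsadi_n)$ such that the unit map $\bS_p\to UR$ has a retraction in spectra. For $n=2$ one can take $UR=\bS_p[K(\Z,3)]$. Consequently, neither $\tsadi_n\to\Sp_{T(n)}$ nor $\widehat\tsadi_n\to\Sp_{T(n)}$ is an equivalence for $n\geq2$.
\end{thm}

At height $1$ we determine the universal example, which turns out to be larger than Yuan's.

\begin{thm}\label{thm:unit}
The commutative ring spectrum underlying the unit of $\tsadi_1$ is $\bS_p[\Z]=\bS[t^{\pm1}]^\wedge_p$, where $t$ is the cardinality $|BC_p|$.
\end{thm}

These theorems are proved in \S\ref{sec:or} and \S\ref{sec:unit}. We do not decide Conjecture \ref{cnj} for $n=1$, and we do not compute the unit of $\tsadi_n$ for $n\geq2$.

The strategy of group completing a higher commutative monoid in spaces is Yuan's; see also \cite{BMS}. He uses Carlsson's solution of the Segal conjecture \cite{Carl}, and at higher heights we need the following extension of it.

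\begin{thm}\label{thm:introsegal}
Let $A$ and $Y$ be $p$-finite spaces. With $A'$ ranging over the isomorphism classes of connected covering spaces of $A$, there is an equivalence
\[
\bigoplus_{A'}\bS_p\big[\Map(A',Y)_{h\Aut(A'/A)}\big]\simeq\bS_p[Y]^A .
\]
\end{thm}

For groupoids this is Carlsson's theorem in the form given by Lewis--May--McClure \cite{LMM}. For $Y=*$ and $A$ simply connected it is a theorem of Lee (see \cite[\S1.1]{Y}). Our proof uses neither. It starts from the theorem of Lun\o e-Nielsen--Rognes \cite{LNR} and Nikolaus--Scholze \cite{NS} on the Tate diagonal for $C_p$. Nikolaus has recently given a short proof of that theorem, and a generalization of it to norms for larger groups \cite{N1,N2}.

\subsection{Applications}

Carmeli--Schlank--Yanovski also conjectured that a presentable, stable, $p$-local, $1$-semiadditive $\infty$-category is $\infty$-semiadditive \cite[Conjecture 1.1.5]{CSY1}, and they proved this under a boundedness hypothesis in \cite{CSY2}. In \S\ref{sub:free} we show that it is false in general.

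\begin{cor}\label{cor:boot}
For every $m\geq1$ there is a presentable, stable, $p$-local $\infty$-category which is $m$-semiadditive but not $(m+1)$-semiadditive. There is also an $\infty$-semiadditive one with a nonzero object of infinite height.
\end{cor}

Theorem \ref{thm:unit} classifies all lifts of the sphere to height $1$.

\begin{cor}
The space of lifts of $\bS_p$ to $\CAlg(\tsadi_1)$ is discrete with $p-1$ points. On these lifts $|BC_p|$ runs through the $(p-1)$st roots of unity in $\Z_p$, and $\bS_p^{\tsadi_1}$ is the one with $|BC_p|=1$.
\end{cor}

\begin{proof}
Put $\Lambda=U\one=\bS_p[\Z]$. The functor $U\colon\tsadi_1\to\Mod_\Lambda$ is conservative, and its symmetric monoidal left adjoint is fully faithful on perfect modules. So $U$ restricts to a symmetric monoidal equivalence between the objects whose underlying module is perfect and the perfect $\Lambda$-modules. A map of commutative algebras $\Lambda\to\bS_p$ with $t\mapsto u$ exhibits $\bS_p$ as the cofiber of $t-u$, which is perfect. The space of lifts is therefore $\Map_{\CAlg}(\Lambda,\bS_p)$, the space of strict units of $\bS_p$. Carmeli showed that this is the discrete group $\F_p^\times$ of Teichm\"uller units \cite[Theorem A, Remark 1.3]{Carm}. The last claim is \cite[Proposition 3.1]{Y}.
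\end{proof}

\section{Higher commutative monoids and group completion}

We fix notation in \S\ref{sub:rec} and prove Theorem \ref{thm:introsegal} in \S\ref{sub:segal}. In \S\ref{sub:free} we turn it into a way of producing higher commutative monoids in spectra.

\subsection{Recollections}\label{sub:rec}

A space is \emph{$p$-finite} if it is $\pi$-finite and its homotopy groups are $p$-groups. For $m\leq\infty$, let $\cS_m\subset\cS$ consist of the $m$-truncated $p$-finite spaces. It is closed under finite limits. Its objects are built from finite sets and the spaces $B^kC_p$, $1\le k\leq m$, by forming total spaces of fibrations.

We write $\CMon_m(\cC)$ for the $\infty$-category of ($p$-typical) \emph{$m$-commutative monoids} in $\cC$. These are the functors $X\colon\Span(\cS_m)\to\cC$ satisfying the \emph{Segal condition} $X(A)\simeq X(*)^A$. We often write $X$ for $X(*)$. A map $f$ in $\cS_m$ induces a restriction $f^*$ and an integration $f_!$, and for $f\colon A\to *$ we put $\int_A=f_!$ and $|A|=f_!f^*$. An object is \emph{$|A|$-complete} if it receives only the zero map from objects on which $|A|$ is invertible. This holds whenever the inverse limit of $X$ along $|A|$ vanishes. \emph{Infinite height} means $|B^kC_p|$-complete for all $k$.

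We use the following facts from \cite{Har,CSY2,BMS}, which are collected in \cite[\S2]{Y}.
\begin{enumerate}
\item[(A)] If $\cC$ is presentably symmetric monoidal, then so is $\CMon_m(\cC)$, and its commutative algebras are the lax symmetric monoidal Segal functors. It is $p$-typically $m$-semiadditive. In particular the norm identifies $X[A]=\colim_AX$ with $X^A$, and the fold map with $\int_A$. Evaluation at $*$ is conservative and preserves limits.
\item[(B)] The $\infty$-category $\CMon_m(\Sp_{(p)})$ is $m$-semiadditive. For $n\geq1$, $\tsadi_n\subset\CMon_n(\Sp_{(p)})$ is the full subcategory of $|B^{n-1}C_p|$-complete objects on which $|B^nC_p|$ is invertible, and $U$ is evaluation at $*$. Each $X\in\tsadi_n$ is $p$-complete, and $X\simeq X^A$ for $n$-connected $p$-finite $A$.
\item[(C)] If a small $\infty$-category $\cC$ has $\cS_m$-indexed colimits, then $A\mapsto\cC^A$ is an $m$-commutative monoid in $\CMon(\mathrm{Cat}_\infty)$, with $f_!$ given by left Kan extension. It is lax symmetric monoidal if $\cC$ has a symmetric monoidal structure preserving these colimits in each variable.
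\end{enumerate}

\subsection{The Segal conjecture for $p$-finite spaces}\label{sub:segal}

Let $\bP Y=\coprod_dY^d_{h\Sigma_d}$ be the free commutative monoid on a space $Y$. Let $K(M)=(M^{\mathrm{gp}})^\wedge_p$ be the $p$-completed group completion. This functor is lax symmetric monoidal, and $K(\bP Y)=\bS_p[Y]$.

Let $A$ be $p$-finite and let $Y\colon A\to\cS$ be a diagram. A point of $\lim_A\bP Y$ is a finite covering $A'\to A$ together with a section of $Y$ over $A'$. Decomposing $A'$ into components gives
\[
\lim_A\bP Y\simeq\bP(N_AY),\qquad N_AY=\coprod_{A'\text{ connected}}\big(\lim_{A'}Y\big)_{h\Aut(A'/A)} .
\]
If $Y$ has $p$-finite values, then $N_AY$ is $p$-finite. We study the comparison map
\[
\theta\colon\ \bS_p[N_AY]=K(\lim_A\bP Y)\longrightarrow\lim_AK(\bP Y)=\lim_A\bS_p[Y].
\]

\begin{dfn}
A space is \emph{admissible} if it is $\pi$-finite and $\pi_i$ is a $p$-group for $i\geq2$. An abelian group $\pi$ is \emph{small} if $\pi[p]$ and $\pi/p$ are finite. A connected space $Y$ is \emph{tame} if there are a connected truncated spectrum $J$ with small homotopy groups and an action of $\Omega^\infty J$ on $Y$ whose homotopy quotient $Y/J$ is admissible.
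\end{dfn}

If $\pi$ is small and $A$ is connected and $p$-finite, then each $\widetilde H^s(A;\pi)$ is a finite $p$-group, by universal coefficients. Theorem \ref{thm:introsegal} is contained in case (a) of the next result.

\begin{thm}\label{thm:segal}
Let $A$ be $p$-finite. Then $\theta$ is an equivalence if \textup{(a)} $Y$ has $p$-finite values, \textup{(b)} $Y$ is constant at a tame space, or \textup{(c)} $Y$ is constant at a set. In cases \textup{(a)} and \textup{(b)}, $\pi_0N_AY$ is finite.
\end{thm}

The first part of the following lemma is the principle behind the inverse limit Adams spectral sequence of \cite{CMP}. The second is related to Bousfield's work on the homology of cosimplicial spaces \cite{Bou}.

\begin{lem}\label{lem:tot}\hfill
\begin{enumerate}
\item If a cone of connective spectra becomes a limit cone after tensoring with $\F_p$, then it becomes a limit cone after $p$-completion.
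\item For $m<\infty$, the functor $\bS_p[-]$ preserves totalizations of cosimplicial objects of $\cS_m$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For connective $E$ we have $E^\wedge_p\simeq\Tot(\F_p^{\otimes\bullet+1}\otimes E)$. For fixed $s$, write $\F_p^{\otimes s+1}\simeq\bigoplus_j\Sigma^{d_j}\F_p$ with finitely many summands in each degree. Then $\F_p^{\otimes s+1}\otimes E\simeq\prod_j\Sigma^{d_j}\F_p\otimes E$, naturally in connective $E$. So each term of the resolution carries our cone to a limit cone, and hence so does the totalization.

(2) Since the $Y^q$ are $m$-truncated, $\Tot Y^\bullet$ agrees with the finite limit $\Tot_kY^\bullet$ for all large $k$. A finite $p$-group acts nilpotently on any finite $\F_p$-vector space. By the Eilenberg--Moore theorem \cite{Dw}, $C^*(-;\F_p)$ therefore takes finite limits of $p$-finite spaces to colimits of commutative $\F_p$-algebras. Letting $k\to\infty$ gives $|C^*(Y^\bullet)|\simeq C^*(\Tot Y^\bullet)$, and this geometric realization can be computed in $\F_p$-modules. All cohomology groups involved are finite, so dualizing gives $C_*(\Tot Y^\bullet)\simeq\Tot C_*(Y^\bullet)$. Now apply (1).
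\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:segal}]
Call $A$ \emph{good} if $\theta$ is an equivalence for every diagram of $p$-finite spaces on $A$. Finite sets are good because $K$ preserves finite products.

\emph{Step 1: $BC_p$ is good.} Here $\theta$ takes the form
\[
\bS_p[Y_{hC_p}]\oplus\bS_p[Y^{hC_p}]\to\bS_p[Y]^{hC_p}.
\]
The second component is the canonical map. The first is natural in all spaces with $C_p$-action, has colimit preserving source, and is an equivalence for $Y=C_p$. It is therefore the norm, up to an automorphism of the source.

Suppose that $Y=X^{\times p}$ with the cyclic action. Then $Y^{hC_p}=X$, and after dividing out the norm, $\theta$ becomes the $p$-completion of the Tate diagonal $\Sigma^\infty_+X\to((\Sigma^\infty_+X)^{\otimes p})^{tC_p}$ \cite[Lemma IV.3.1]{NS}. The Tate diagonal of a bounded below spectrum is a $p$-completion \cite[Theorem III.1.7]{NS}, so $\theta$ is an equivalence.

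A general $Y$ is the totalization of $Y^\bullet=\Map(C_p^{\bullet+1},Y)$ with the conjugation action, and each term has the form $X^{\times p}$. Homotopy fixed points preserve this totalization. So do homotopy orbits, since $\cS_{/BC_p}\to\cS$ preserves weakly contractible limits. The cosimplicial spaces $Y^\bullet$, $(Y^\bullet)^{hC_p}$ and $(Y^\bullet)_{hC_p}$ lie in a single $\cS_m$. By Lemma \ref{lem:tot}(2), $\theta_Y=\Tot\theta_{Y^\bullet}$ is an equivalence.

\emph{Step 2: if $A\to B$ has good base and good fibers $A_b$, then $A$ is good.} Indeed, $\theta$ factors as
\[
K\big(\lim_{b\in B}\bP(N_{A_b}Y)\big)\to\lim_{b\in B}K\big(\bP(N_{A_b}Y)\big)\to\lim_{b\in B}\lim_{A_b}\bS_p[Y],
\]
and the spaces $N_{A_b}Y$ are $p$-finite. In particular every object of $\cS_1$ is good.

\emph{Step 3: if $A$ is simply connected and $\Omega A$ is good, then $A$ is good.} Let $A_q=(\Omega A)^q$ be the \v Cech nerve of a point of $A_{-1}=A$, and put $M^q=\lim_{A_q}\bP Y$. The $A_q$ with $q\geq0$ are good, so we must show that $K(M^{-1})\simeq\Tot K(M^\bullet)$.

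Let $M^q_d\subset M^q$ consist of the coverings of degree $d$, and let $N^q_d\subset M^q_d$ consist of the connected ones. The face maps of $A_\bullet$, including the augmentation, have connected fibers, so they pull connected coverings back to connected coverings. Hence $K(M^\bullet)\simeq\prod_{d\geq1}\bS_p[N^\bullet_d]$ as augmented \emph{semi}cosimplicial spectra, the product being finite in each degree. Totalizations can be computed semicosimplicially, so we may treat each $d$ separately. For $d=1$ we have $N_1^q=\lim_{A_q}Y$, and Lemma \ref{lem:tot}(2) applies.

For $d>1$, the spaces $N^{-1}_d$ and $N^0_d$ are empty. The disconnected coverings form a cosimplicial subspace of $M_d^\bullet$. Collapsing it to a base point extends $(N_d^\bullet)_+$ to a pointed cosimplicial object $Z^\bullet$ of some $\cS_m$. Since $Z^0=*$ and the base point is a component of every $Z^q$, we have $\Tot Z^\bullet=*$. Lemma \ref{lem:tot}(2) gives $\lim\bS_p[N^\bullet_d]=0$, as required.

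Case (a) follows by induction on the truncation level of $A$, applying Steps 2 and 3 to $A\to\tau_{\leq1}A$.

\emph{Step 4: $Y$ constant, connected and admissible.} Let $Y'\to Y$ be the covering belonging to a Sylow $p$-subgroup of $\pi_1Y$, so that $Y'$ is $p$-finite. Let $e\colon\bP Y\to\bP Y'\to\bP Y$ be the transfer followed by the projection. It acts by zero on the cofiber of $\theta_Y$, by (a) for $Y'$. It suffices to show that $e$ acts invertibly on $\bS_p[N_AY]$ for all $A$, including $A=*$.

Decompose $N_AY$ by the degree of $A'$. The map $e$ sends $s\colon A'\to Y$ to $A'\times_YY'\to Y$, whose components have degree at least that of $A'$. The components of the same degree correspond to the lifts of $s$ to $Y'$. Thus $e$ is triangular, and its diagonal part is the transfer followed by the projection for the covering $N_AY'\to N_AY$. The number of lifts of $s$ is the number of fixed points of the $p$-group $\pi_1A'$ on a set of order prime to $p$, so it is prime to $p$. Hence $e$ is an isomorphism on mod $p$ homology.

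\emph{Step 5: $Y$ tame.} Let $Y_r\to Y/J$ be the principal bundle induced from $Y$ along $J\to J/p^r$. Each $Y_r$ is connected and admissible. We claim that for connected $p$-finite $A'$, the map
\[
\colim_rH^*(\Map(A',Y_r);\F_p)\to H^*(\Map(A',Y);\F_p)
\]
is an isomorphism of degreewise finite groups. By the Serre spectral sequence, it suffices to check this on the fibers over the $\pi$-finite space $\Map(A',Y/J)$. These fibers are the spaces of nullhomotopies of a class in $\pi_{-1}J^{A'}$ and of its images modulo $p^r$.

Write $J^{A'}=J\oplus E$. The homotopy groups of $E$ are finite $p$-groups, so they are pro-isomorphic to those of the tower $E/p^r$. Thus either the fibers for $Y$ and for all large $r$ are empty, or we are comparing $\Omega^\infty(J\oplus E)$ with the tower $\Omega^\infty((J\oplus E)/p^r)$. For $E$ the claim is now clear. For $J$ we may $p$-complete, and Postnikov induction reduces us to the classical cases $K(\Z/p,i)$ and $K(\Z_p,i)$, $i\geq1$.

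The claim passes to homotopy orbits for $\Aut(A'/A)$. So $\pi_0N_AY$ is finite, and $\bS_p[N_AY]\simeq\lim_r\bS_p[N_AY_r]$ by Lemma \ref{lem:tot}(1). This includes the case $A=*$, so $\theta_Y=\lim_r\theta_{Y_r}$. Step 4 now gives (b).

\emph{Step 6: $Y$ a set} (compare \cite{BS}). Since $N_AY=N_A(*)\times Y$, we must show that $\bigoplus_Y(\bS/p)^A\to(\bigoplus_Y\bS/p)^A$ is an equivalence. Choose finite skeleta $A^{(k)}$. The groups $\pi_i(\bS/p)^{A^{(k)}}$ are finite, and by (a) so is their limit $\pi_i(\bS/p)^A$. This tower is therefore pro-constant. It remains so after summing over $Y$, and the Milnor sequence finishes the proof.
\end{proof}

\subsection{Higher commutative monoids from free monoids}\label{sub:free}

The monoids we need are free on infinitely many components, and we group complete them with a product in place of a sum.

\begin{cnstr}
The \emph{basis} of a free commutative monoid $\bP N$ is $\pi_0N$. A map of free commutative monoids is \emph{proper} if each basis element of the target occurs in the images of only finitely many basis elements. Let $\mathcal F\subset\CMon(\cS)$ be the subcategory of free monoids and proper maps.

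Consider pairs $(M,I)$, where $M\in\mathcal F$ and $I\subset M$ is generated by a cofinite part of the basis. Properness lets us pull back $I$, so these pairs form a Cartesian fibration over $\mathcal F$. Let $\hK\colon\mathcal F\to\Sp$ be the right Kan extension of $(M,I)\mapsto K(M)/K(I)$. It is computed fiberwise, so
\[
\hK(\bP N)\simeq\prod_{x\in\pi_0N}\bS_p[N_x],
\]
where $N_x$ denotes the component of $x$.
\end{cnstr}

Note that for $k\geq 1$, every map $B^kC_p\to\bP Y$ is a sum of maps to components of $Y$ and, if $k=1$, of families pushed forward from $*\to BC_p$.

\begin{prop}\label{prop:crit}
Let $M\in\CMon_m(\cS)$ have underlying commutative monoid $\bP Y$. Assume that:
\begin{enumerate}
\item every component of $Y$ is tame;
\item for each $y\in\pi_0Y$ and each integer $1\leq k\leq m$, only finitely many $z\in\pi_0Y$ admit a map $Z\colon B^kC_p\to Y_z$ such that $y$ occurs in $\int Z$.
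\end{enumerate}
Then $M$ is a functor $\Span(\cS_m)\to\mathcal F$, and $\hK M:=\hK\circ M$ is an $m$-commutative monoid in $p$-complete spectra.
\end{prop}

\begin{proof}
We have $M(A)=\bigoplus_y\bP(N_AY_y)$, compatibly with restriction. Say that the $y$th summand has \emph{type} $y$. By Theorem \ref{thm:segal}(b) there are finitely many basis elements of each type, so restrictions are proper.

Consider the following property of $F\in\cS_m$: each $y$ occurs in $\int_F$ of families of only finitely many types. It holds for finite sets, and for $B^kC_p$ by (2). It passes to total spaces of fibrations by integrating in two stages. So it holds for the fibers of any map $f$ in $\cS_m$, and therefore $f_!$ is proper.

The submonoids which omit finitely many types are cofinal among the $I$ and are preserved by restriction. The Segal map of $\hK M$ is thus the product over $y$ of the maps $\theta$ for $Y_y$, which are equivalences.
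\end{proof}

\begin{exm}\label{exm:spaces}
For $1\leq n\leq\infty$, the $\infty$-category $\cS_{n-1}$ has $\cS_n$-indexed colimits, given by truncating the colimit in spaces. By (C), $M_n=\cS_{n-1}^{\simeq}$ is an $n$-commutative monoid. It is free on the admissible spaces $B\Aut(F)$, for $F\in\cS_{n-1}$ connected. Let $F'$ be the colimit of a family over $B^kC_p$ with fiber $F$. Then $|\pi_iF|\leq p|\pi_iF'|$ for all $i$, and $\pi_iF=\pi_iF'$ for $i>k$. This leaves finitely many possibilities for $F$. Proposition \ref{prop:crit} gives an $n$-commutative monoid
\[
X_n=\hK M_n=\prod_F\bS_p[B\Aut(F)].
\]
For $1\leq k<n$, the endomorphism $|B^kC_p|$ carries the factor of $F$ to the factor of $F\times B^kC_p$. It strictly raises the complete filtration of $\pi_*X_n$ by $\prod_i|\pi_iF|$, so the inverse limit along it vanishes. The same is true for $k=0$ by $p$-completeness. For finite $n$, $|B^nC_p|$ is the identity. So $X_n\in\tsadi_n$ for finite $n$, and $X_\infty$ has infinite height. The object $X_1$ is Yuan's sphere.
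\end{exm}

\begin{proof}[Proof of Corollary \ref{cor:boot}]
The object $X_\infty\in\CMon_\infty(\Sp_{(p)})$ proves the second statement. For the first, take $\cC=\CMon_m(\Sp_{(p)})$. The inclusion $\cS_m\subset\cS_\infty$ preserves $\cS_m$-indexed colimits, so it induces a map $X_{m+1}\to X_\infty$ in $\cC$. On underlying spectra this is the inclusion of a nonzero factor.

Suppose that $\cC$ is $(m+1)$-semiadditive. The restriction functor $\CMon_{m+1}(\Sp_{(p)})\to\cC$ preserves limits, so it is $(m+1)$-semiadditive and preserves cardinalities \cite[\S3.2]{CSY1}. Then in $\cC$ the endomorphism $|B^{m+1}C_p|$ is invertible on $X_{m+1}$, while the inverse limit of $X_\infty$ along it vanishes. This forces our map to be zero, a contradiction.
\end{proof}

\section{Oriented algebras of height $n$}\label{sec:or}

We now prove Theorem \ref{thm:main}, by applying the results above to monoids which already carry a Fourier transform.

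\subsection{Orientations}\label{sub:or}

Let $R$ be a commutative algebra in a $p$-typically $n$-semiadditive presentably symmetric monoidal $\infty$-category, and let $R^\times$ be its connective spectrum of units. For $A=B^kC_p$ with $0\leq k\leq n$, put $A^*=B^{n-k}C_p$, and write $(a,\xi)\mapsto a\xi$ for the cup product $A\times A^*\to B^nC_p$. A map $\omega\colon\Sigma^n\F_p\to R^\times$ induces a map of augmented commutative $R$-algebras, the \emph{Fourier transform} \cite{BCSY}:
\[
\Phi\colon R[A]\to R^{A^*},\qquad(\Phi f)(\xi)=\int_{a\in A}f(a)\,\omega(a\xi).
\]
The formula uses the norm $R[A]\simeq R^A$. One calls $\omega$ an \emph{$\F_p$-orientation of height $n$} if these $n+1$ maps are equivalences. The same then holds for finite products of such $A$.

We call $\omega$ \emph{normalized} if, for all $0\leq k\leq n$,
\begin{equation}\label{eq:norm}
\int_{\xi\in A^*}\omega(a\xi)=\delta(a)\quad\text{in }\pi_0R^A,
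\end{equation}
where $\delta=0_!1$ is the pushforward of $1$ from the base point. This condition is preserved by algebra maps. It gives
\[
(\Phi\Phi f)(b)=\int_af(a)\,\delta(a\pm b)=f(\mp b),
\]
so a normalized $\omega$ is an orientation. Setting $a=0$ in \eqref{eq:norm} for $k=0,1$ gives
\begin{equation}\label{eq:card}
|B^nC_p|=1,\qquad|B^{n-1}C_p|=p.
\end{equation}

\subsection{The case of height 2}

\begin{prop}\label{prop:two}
The ring spectrum $\bS_p[K(\Z,3)]$ underlies an $\F_p$-oriented commutative algebra in $\tsadi_2$.
\end{prop}

\begin{proof}
Let $\Vect$ be the ordinary category of complex vector spaces. Let $\mathcal V\subset\Mod_{\Vect}(\mathrm{Pr}^{\mathrm L})$ be the full symmetric monoidal subcategory on the finite powers $\Vect^r$; these are the $2$-vector spaces of Kapranov--Voevodsky. An equivalence permutes the simple objects, so $\mathcal V^\simeq=\bP(B^2\bC^\times)$, with $\bC^\times$ discrete.

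Colimits over spaces in $\Mod_{\Vect}(\mathrm{Pr}^{\mathrm L})$ agree with limits. For connected $A\in\cS_2$, the limit of a diagram $A\to B^2\bC^\times$ is the category of twisted local systems on $A$. It is zero if the twist is nontrivial on $\pi_2A$. Otherwise it is the category of modules over a twisted group algebra of $\pi_1A$, which is semisimple. Hence $\mathcal V$ is closed under $\cS_2$-indexed colimits.

By (C), $R(A)=K((\mathcal V^A)^\simeq)$ is a lax symmetric monoidal functor on $\Span(\cS_2)$. The space $B^2\bC^\times$ is tame, with $J=\Sigma^2\bC^\times$, so $R$ satisfies the Segal condition by Theorem \ref{thm:segal}(b). The exponential sequence gives $R(*)=\bS_p[B^2\bC^\times]\simeq\bS_p[K(\Z,3)]$.

An embedding $C_p\subset\bC^\times$ defines $\omega\colon\Sigma^2\F_p\to R^\times$. We check \eqref{eq:norm} in $\mathcal V^A$.
\begin{itemize}
\item For $k=0$, the limit of $\omega^a$ over $B^2C_p$ is $\Vect$ if $a=0$, and is zero otherwise.
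\item For $k=1$, the left side is $\mathrm{Rep}(C_p)$, with $\pi_1A$ acting by tensoring with characters. This action is free and transitive on the simple objects, so the family is $\delta$.
\item For $k=2$, $\delta$ is $\mathrm{Rep}(C_p)$, with $\pi_2A=C_p$ acting tautologically on each representation. Its isotypic decomposition is $\bigoplus_\xi\omega^\xi$.
\end{itemize}
So $R$ is oriented. It lies in $\tsadi_2$ by \eqref{eq:card}, since it is $p$-complete.
\end{proof}

\subsection{A substitute for higher vector spaces}

From now on $n\geq3$. We replace $\mathcal V^\simeq$ by an abstractly defined algebra. Its construction combines the categorification of orientations from \cite[\S5]{BCSY} with a passage to an algebraic closure in the spirit of \cite{BSY}. The motivating picture is that of the algebraically closed higher vector spaces studied by Johnson-Freyd and Reutter, but no results about these are used.

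\begin{prop}\label{prop:V}
There is a nonzero $n$-truncated $V\in\CAlg(\CMon_n(\cS))$ with a normalized orientation $\omega$ of height $n$, such that $[\Sigma^k\F_p,V^\times]$ is zero for $0\leq k<n$ and is generated by $\omega$ for $k=n$.
\end{prop}

\begin{proof}
We first ignore the last condition. Let $1\leq j\leq n$. Suppose that $\cC$ is nonzero, presentably symmetric monoidal and $p$-typically $n$-semiadditive, that its mapping spaces are $(j-1)$-truncated, and that its unit has an orientation of height $j-1$. For $j=1$ we take $\cC=\Vect$.

Let $V_j$ be the maximal subgroupoid of the closure of $\one\in\cC$ under $\cS_n$-indexed colimits. By (C), it is a nonzero $j$-truncated commutative algebra in $\CMon_n(\cS)$. The orientation deloops to a map $\omega\colon\Sigma^j\F_p\to V_j^\times$, which we claim is normalized.

Let $A=B^kC_p$ with $1\leq k\leq j$, and let $L\in\cC^A$ be the left side of \eqref{eq:norm}. The fold map $L(0)=\one[A^*]\to\one$ is adjoint to a map $L\to0_*\one\simeq0_!\one$. Its stalk at $0$ is the Fourier transform $\one[A^*]\to\one^{\Omega A}$ of height $j-1$. As $A$ is connected, $L\simeq0_!\one$.

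For $k=j$ this equivalence reads $\bigoplus_{a\in C_p}\omega^a\simeq0_*\one$. Taking limits over $B^jC_p$ gives $\bigoplus_a\lim\omega^a\simeq\one$. The summand $a=0$ already maps by an equivalence, because mapping spaces are $(j-1)$-truncated. So the other summands vanish, which is \eqref{eq:norm} for $k=0$.

The $V_j$-modules in $\CMon_n(\tau_{\leq j}\cS)$ now satisfy the hypotheses on $\cC$ for $j+1$. By induction we obtain $V=V_n$.

To arrange the last condition, we work in $\CMon_n(\tau_{\leq n}\cS)$. A map $\phi\colon\Sigma^k\F_p\to V^\times$ determines a map of $V$-algebras $V^{A^*}\simeq V[A]\to V$, whose target we denote by $V(\phi)$. Evaluation at $\xi\in A^*$ likewise gives a $V^{A^*}$-algebra $V(\xi)$. By semiadditivity, tensor products preserve $A^*$-indexed limits, so
\[
V(\phi)\simeq\lim_{\xi\in A^*}V(\phi)\otimes_{V^{A^*}}V(\xi).
\]
One of the algebras on the right is therefore nonzero. Over it, $\phi$ becomes $\omega(-\cdot\xi)$, which is null if $k<n$ and is a multiple of $\omega$ if $k=n$.

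Since $p$-finite spaces have finite skeleta, filtered colimits of our $n$-truncated algebras are computed on underlying spaces. They preserve the condition $0\neq1$. They also commute with $[\Sigma^k\F_p,(-)^\times]$, because the spectrum $\F_p$ has finite type. Iterating the previous step transfinitely proves the proposition.
\end{proof}

Fix such a $V$. Put $J=\tau_{\geq1}V^\times$, so that $\Omega^\infty J$ acts on each component $V_x$ of $V$ by multiplication. The spectrum $\tau_{\leq n}(\bS/p)$ is a finite extension of spectra $\Sigma^k\F_p$ with $k\geq0$. Hence $[\Sigma^i\bS/p,V^\times]$ is finite for $i\geq0$, and so \emph{the homotopy groups of $J$ are small}.

For $x\in V$ and a nonempty finite set $S$, let $D_S(x)$ be the fiber over $x$ of the sum map $V^S\to V$. Call $x$ \emph{indecomposable} if the map $S\to D_S(x)$ picking out the trivial decompositions is an equivalence for every $S$.

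\begin{lem}\label{lem:free}\hfill
\begin{enumerate}
\item Each $D_S(x)$ is discrete.
\item The point $x$ is indecomposable if and only if $\omega\cdot x\colon C_p\to\pi_n(V_x)[p]$ is bijective. In particular, $1$ is indecomposable.
\item If $V^{\mathrm{ind}}\subset V$ consists of the indecomposables, then $\bP(V^{\mathrm{ind}})\to V$ is an inclusion of components.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be a finite $\F_p$-vector space. The Fourier transform $V^S\simeq V^{B^nS^\vee}$ turns the sum map into evaluation at the base point. Since $V$ is $n$-truncated, $D_S(x)\simeq\mathrm{Hom}(S^\vee,\pi_nV_x)$, naturally in $S$. Thus $D_S(x)$ is discrete, and $D_{S\times T}(x)\simeq D_S(x)\times D_T(x)$. Passing to retracts, both statements hold for all nonempty finite sets.

This proves (1) and shows that indecomposability can be tested on $S=C_p$, which is the criterion in (2). For $x=1$, the map is surjective by Proposition \ref{prop:V} and injective because $0\neq1$.

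Taking the fiber of the product formula over $(x_s)\in D_S(x)$ gives $D_T(\sum_sx_s)\simeq\prod_sD_T(x_s)$. In particular, addition on the monoid $D_T(0)$ is bijective, so $D_T(0)=*$. Addition on the component $V_0$ is then an equivalence, so $V_0$ is contractible. For indecomposable $x_1,\dots,x_r$ we obtain $D_T(\sum x_i)=T^r$. So every decomposition of $\sum x_i$ is a regrouping of its terms, and the sum is indecomposable only if $r=1$. The fiber of $(V^{\mathrm{ind}})^d\to V$ over it is thus a $\Sigma_d$-torsor if $d=r$, and is empty otherwise. This is (3).
\end{proof}

\subsection{The monoid generated by the unit}

Let $\mathcal G\subset\pi_0V$ be the smallest subset which contains $1$ and contains $\int_AZ$ whenever
\begin{equation}\label{eq:gen}
A=B^kC_p,\quad1\leq k\leq n-2,\qquad Z\colon A\to V_z,\quad z\in\mathcal G.
\end{equation}
The bound on $k$ makes $A^*$ simply connected. In the next two proofs, given \eqref{eq:gen}, we put $x=\int_AZ=(\Phi Z)(0)$. We let $C$ be the component of $Z$ in $V^A$, and we let $D$ be the fiber of $\int_A\colon C\to V_x$. The Fourier transform identifies $D$ with a union of components of $\Map_*(A^*,V_x)$.

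\begin{lem}\label{lem:tame}
Every $x\in\mathcal G$ is indecomposable, and $V_x/J$ is admissible.
\end{lem}

\begin{proof}
This holds for $x=1$. Suppose it holds for $z$ in \eqref{eq:gen}. Since $A$ is connected, $Z$ has only trivial decompositions in the monoid $V^A$, and hence so does $\Phi Z$ in $V^{A^*}$. Decompositions of $\Phi Z$ are sections of a covering of the simply connected space $A^*$ with fiber $D_S(x)$. So $x$ is indecomposable.

The map $\Map(A,V_z)/J\to\Map(A,V_z/J)$ has admissible target, and its nonempty fibers are copies of the $p$-finite space $\Map_*(A,\Omega^\infty J)$. So $C/J$ is admissible.

We show by descending induction on $j\geq1$ that $\pi_j(V_x/J)$ is finite, and is a $p$-group if $j\geq2$. It vanishes for $j>n+1$. Assume the claim above degree $j$. For $i>j$, the map $\pi_iJ\to\pi_iV_x$ has finite kernel and cokernel, so $\pi_iV_x$ is small. By obstruction theory, $\pi_{j-1}D$ is built from subquotients of the groups
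\[
\widetilde H^s(A^*;\pi_{j-1+s}V_x),\qquad s\geq2.
\]
Here $j-1+s>j$, so these are finite $p$-groups. Thus $\pi_{j-1}D$ is finite, and is a $p$-group if $j\geq2$. The exact sequence $\pi_j(C/J)\to\pi_j(V_x/J)\to\pi_{j-1}D$ completes the induction.
\end{proof}

By Lemma \ref{lem:free}, $M=\bP(\coprod_{x\in\mathcal G}V_x)$ is a union of components of $V$.

\begin{lem}\label{lem:closed}
The submonoid $M\subset V$ is closed under $\int_F$ for every $F\in\cS_n$.
\end{lem}

\begin{proof}
Integrating in stages, it suffices to treat maps $\psi\colon B^iC_p\to V_x$ with $x\in\mathcal G$ and $1\leq i\leq n$. For $i\leq n-2$ this is the definition of $\mathcal G$. For $i=n$, Lemma \ref{lem:free}(2) gives $\psi\simeq\omega^ax$, whose integral is $x$ or $0$ by \eqref{eq:norm}. It remains to treat $B=B^{n-1}C_p$, which we do by induction on the construction of $x$.

Let $x=1$. Since $n\geq3$, the Freudenthal theorem shows that $\Sigma^\infty B\to\Sigma^{n-1}\F_p$ is an equivalence on $n$-truncations. So $\psi$ is constant by Proposition \ref{prop:V}, and $\int_B\psi=p$ by \eqref{eq:card}.

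Now let $x=\int_AZ$ as in \eqref{eq:gen}, with the claim known for $z$. The group $A$ acts on $C$ by translation. The quotient $C_{hA}$ parametrizes $A$-torsors equipped with a map to $V_z$, and integration over the torsor defines
\[
q\colon C_{hA}\to V_x,
\]
with fiber $D_{hA}$. We claim that this fiber is $(k-1)$-truncated.

The space $D\subset\Map_*(B^{n-k}C_p,V_x)$ is $k$-truncated, with $\pi_kD=\pi_n(V_x)[p]$ at every base point. Translation by $a\in A$ is multiplication by $a$ in the group algebra $V[A]$, and $\Phi$ is a map of augmented algebras. So $a$ acts on $D$ by multiplication with the pointed map $\xi\mapsto\omega(a\xi)$. Every orbit map $A\to D$ therefore induces on $\pi_k$ the isomorphism of Lemma \ref{lem:free}(2), up to sign. This proves the claim.

Since $B$ is $(n-2)$-connected and $k\leq n-2$, it follows that $\psi$ lifts along $q$. The lift consists of an $A$-torsor $E\to B$ and a map $\widetilde Z\colon E\to V_z$ whose fiberwise integral is $\psi$. Hence $\int_B\psi=\int_E\widetilde Z$. The torsor is classified by an element of $H^{k+1}(B;\F_p)$. If this element is nonzero, then $k=n-2$ and $E$ is contractible, so the integral is $z$. If it is zero, then $E=A\times B$ and the integral is $\int_A\int_B\widetilde Z$. The inner integral takes values in $M$ by the inductive hypothesis, and $M$ is closed under $\int_A$.
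\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $n=2$ the algebra is given by Proposition \ref{prop:two}. Let $n\geq3$. By Lemma \ref{lem:closed}, $M$ is an $n$-commutative submonoid of $V$. The connected group $B^nC_p$ acts on it through $\omega$. So $\Phi$ and its inverse restrict to equivalences $M(A)\simeq M(A^*)$.

We apply Proposition \ref{prop:crit}. Condition (1) is Lemma \ref{lem:tame}. For (2), note that a map $Z\colon A\to V_z$ is a basis element of $M(A)$, so that $\Phi Z$ is a basis element of $M(A^*)$. If $y$ occurs in $\int_AZ=(\Phi Z)(0)$, then $\Phi Z$ has type $y$, and there are only finitely many such basis elements. We obtain an $n$-commutative monoid
\[
X=\hK M=\prod_{x\in\mathcal G}\bS_p[V_x].
\]
The identities \eqref{eq:card} hold as endomorphisms of $M$, hence of $X$, so $X\in\tsadi_n$.

By functoriality $B^nC_p$ acts on $X$, making it a module over $R_0=\one[B^nC_p]\in\CAlg(\tsadi_n)$. Let $Q$ be the sum of the cofibers of the $n+1$ Fourier transforms of the tautological map $\Sigma^n\F_p\to R_0^\times$. This is a dualizable $R_0$-module. Tensoring one of these Fourier transforms with $X$ gives the composite
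\[
X^A\xrightarrow{\ \mathrm{pr}^*\ }X^{A\times A^*}\xrightarrow{\ \omega\ }X^{A\times A^*}\xrightarrow{\ \mathrm{pr}_!\ }X^{A^*}.
\]
Each arrow is $\hK$ of the corresponding arrow for $M$; for the middle one, this is the naturality of the comparison map $\hK(\lim)\to\lim\hK$. The composite is thus an equivalence, and $Q\otimes_{R_0}X=0$.

Let $L$ be the symmetric monoidal localization of $\Mod_{R_0}(\tsadi_n)$ away from the localizing ideal generated by $Q$. Since $Q$ is dualizable, the local objects are exactly those annihilated by tensoring with $Q$. So the commutative algebra $R=LR_0$ is oriented, and $X$ is local. The map $R_0\to X$ given by $1\in M$ therefore factors through $R$. Projecting to the factor indexed by $1\in\mathcal G$, we get a composite
\[
\bS_p\to UR\to UX\to\bS_p[\Omega^\infty J]\to\bS_p
\]
which is the identity.

Finally, for every $n\geq2$, $\Mod_R(\tsadi_n)$ is an algebra over both $\tsadi_n$ and $\widehat\tsadi_n$. If either were $\Sp_{T(n)}$, then the endomorphism spectrum $UR$ of its unit would be $T(n)$-local, and so would the retract $\bS_p$. This is false, since the smash product of $\bS_p$ with a finite complex of type $n+1$ is nonzero.
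\end{proof}

\section{The unit of $\tsadi_1$}\label{sec:unit}

To prove Theorem \ref{thm:unit}, we modify Yuan's construction so that the passage to orbits records the orders of the stabilizers.

\begin{cnstr}
Let $\mathcal L$ be the $(2,1)$-category of pairs $(B,\ell)$ with $B\in\cS_1$ and $\ell\colon\pi_0B\to\Z$. A morphism is a map $f\colon B\to B'$ with $\ell\leq\ell'f$. Give $\mathcal L$ the tensor product $(B\times B',\ell+\ell')$. Colimits indexed by $A\in\cS_1$ are given by total spaces, so (C) applies. An object of $\mathcal L^A$ is a pair $(B,\ell)$ with a map $B\to A$.

Call $f$ a \emph{contraction} if it has connected fibers and $\ell'f=\ell+\log_p|\ker\pi_1f|$. Contractions are closed under composition, restriction, pushforward, sums and tensor products. The wide subcategories $\cW(A)\subset\mathcal L^A$ which they span thus form a lax symmetric monoidal subfunctor. Taking classifying spaces, we obtain a lax symmetric monoidal functor
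\[
T\colon\Span(\cS_1)\to\Sp_{(p)},\qquad T(A)=K(|\cW(A)|).
\]
\end{cnstr}

\begin{lem}
The functor $T$ is a commutative algebra in $\tsadi_1$, with $UT=\bS_p[\Z]$ and $|BC_p|=t$.
\end{lem}

\begin{proof}
A map $B\to A$ factors uniquely as a map with connected fibers $B\to\bar B$ followed by a finite covering. There is a unique label on $\bar B$ making the first map a contraction. This exhibits the groupoid $\Map(A,\bP\Z)$ of labelled coverings as a reflective subcategory of $\cW(A)$. So $\Map(A,\bP\Z)\simeq|\cW(A)|$, compatibly with restriction, sums and products. Hence $T(*)=\bS_p[\Z]$, and the Segal condition is Theorem \ref{thm:segal}(c). The contraction $(BC_p,0)\to(*,1)$ shows that $|BC_p|=t$, which is a unit.
\end{proof}

Let $\mathcal P$ be the $\infty$-category of product preserving functors $\Span(\cS_1)\to\Sp$. Let $\cO\subset\cS_1$ consist of the connected spaces, and let $j_!\colon\mathrm{Fun}(\cO^{\mathrm{op}},\Sp)\to\mathcal P$ be left adjoint to restriction.

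\begin{lem}\label{lem:j}
For $H\colon\cO^{\mathrm{op}}\to\Sp$, the integration maps induce an equivalence
\[
\colim_{(B\to A)\in(\cO_{/A})^\simeq}H(B)\simeq(j_!H)(A).
\]
Moreover, $\hom(j_!H,X)\simeq\hom(H(*),UX)$ for $X\in\tsadi_1$.
\end{lem}

\begin{proof}
Both sides of the first formula preserve colimits in $H$. For $H=\Sigma^\infty_+\Map(-,B')$, the functor $j_!H$ is the group completion of $\Map_{\Span}(B',-)$, and the formula is the decomposition of a span into connected components. The second statement holds because, by the Segal condition, $X|_{\cO^{\mathrm{op}}}$ is right Kan extended from the point.
\end{proof}

We finish with a rank filtration, modelled on Quillen's \cite{Q}.

\begin{proof}[Proof of Theorem \ref{thm:unit}]
The unit of $\tsadi_1$ corepresents $U$. So we must show that evaluation at $1$ is an equivalence $\hom(T,X)\to UX$ for each $X\in\tsadi_1$. As $X$ is $p$-complete, we may replace $T$ by $E=|\cW(-)|^{\mathrm{gp}}\in\mathcal P$.

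The $q$-simplices of the nerve of $\cW(A)$ form the free commutative monoid on the connected chains of contractions $B_0\to\dots\to B_q$ over $A$. Define the \emph{rank} of such a chain to be $\log_p|\ker(\pi_1B_0\to\pi_1B_q)|$. Spans preserve rank and simplicial operators do not increase it. The chains of rank at most $r$ therefore define $E_r\in\mathcal P$, and $E=\colim_rE_r$.

For $B\in\cO$, the chains over $B$ of rank at most $r$ such that $B_q\to B$ has connected fibers form a simplicial space, contravariantly in $B$. Collapse the chains of rank less than $r$ to a base point. In the quotient, let $P_r(B)$ consist of the base point and the chains for which $B_q\to B$ is an equivalence. This is a simplicial subfunctor, since the last face map lowers the rank unless $B_{q-1}\simeq B_q$.

A connected chain over $A$ is the same as an object $B\to A$ of $\cO_{/A}$ together with a chain ending in $B$. Lemma \ref{lem:j}, applied in each simplicial degree, shows that $j_!\Sigma^\infty|P_r|\to E_r/E_{r-1}$ is an equivalence. Hence
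\[
\hom(E_r/E_{r-1},X)\simeq\hom(\Sigma^\infty|P_r(*)|,UX).
\]
Maps with connected fibers from $BG$ to groupoids correspond to normal subgroups of $G$, and the labels in a chain are determined by the first one. So
\[
|P_r(*)|\simeq\bigvee_{\ell\in\Z}\ \bigvee_{|G|=p^r}S(G)_{h\Aut(BG)},
\]
where $S(G)$ is the nerve of the poset of normal subgroups of $G$, modulo the chains which omit $1$ or $G$. For $G\neq1$, this is the double suspension of the poset of proper nontrivial normal subgroups.

If $G$ is not elementary abelian, its Frattini subgroup $F$ is nontrivial, and the inequalities $N\leq NF\geq F$ contract that poset. So $G$ contributes nothing.

If $G=\F_p^r$, the action on $S(G)$ factors through $B\Aut(BG)\to B\mathrm{GL}_r(\F_p)$, whose fiber $B^2G$ is simply connected. By (B), we may replace $\Aut(BG)$ by $\mathrm{GL}_r(\F_p)$ when mapping into $UX$. By the Solomon--Tits theorem, $\widetilde H_*(S(G);\F_p)$ is the Steinberg module, placed in degree $r$. This module is projective and irreducible of dimension $p^{r(r-1)/2}$ \cite{Hum}. For $r\geq2$ all of its group homology therefore vanishes, and again $G$ contributes nothing. For $r=1$ we have $S(G)=S^1$, with the trivial action of a group of order prime to $p$.

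We conclude that $\hom(E,X)\simeq\hom(E_1,X)$ is the fiber of a map
\[
\partial\colon\prod_{\ell\in\Z}UX\simeq\hom(E_0,X)\longrightarrow\hom(\Sigma^{-1}E_1/E_0,X)\simeq\prod_{\ell\in\Z}UX.
\]
The identifications are given by evaluation at the objects $(*,\ell)$ and at the contractions $(BC_p,\ell)\to(*,\ell+1)$. Since $(BC_p,\ell)=|BC_p|\cdot(*,\ell)$ in $E_0$, on homotopy groups we have
\[
(\partial x)_\ell=\pm\big(x_{\ell+1}-|BC_p|\,x_\ell\big).
\]
As $|BC_p|$ is invertible on $X$, this map is surjective, and its kernel projects isomorphically to the coordinate $\ell=0$. That projection is evaluation at $1$.
\end{proof}

\end{document}
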